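\documentclass[12pt,oneside]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,tikz-cd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corollaryx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\renewcommand{\AA}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\GG}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\renewcommand{\O}{\mathcal O}
\renewcommand{\H}{\mathcal H}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Z}{\mathcal Z}
\newcommand{\DB}{\underline{\Omega}}
\newcommand{\tK}{\widetilde K_0}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
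\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\codim}{codim}

\title{On vector bundles and higher Du Bois singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify vector bundles of every rank on affine cones, and more generally on graded affine schemes over $\CC$, in terms of Chern classes. In particular, bundles of rank $r$ on the cone over a smooth projectively normal variety $X$ correspond bijectively to the elements of $\bigoplus_{0<p<r}\bigoplus_{m>0}H^p(X,\Omega^p_{X/\QQ}(m))$. We deduce that the Bass--Quillen theorem holds in rank at most $k+1$ on seminormal varieties with pre-$k$-Du Bois singularities. For varieties defined over $\overline\QQ$, we determine from the Du Bois complexes the exact rank at which it first fails.
\end{abstract}

\section{Introduction}

Let $X$ be a complex affine variety. If $X$ is smooth, then every vector bundle on $X\times\AA^1$ is pulled back from $X$, by the theorems of Quillen, Suslin and Lindel \cite{Qui,Lin}. For singular $X$ the answer is known in rank one, where the same statement holds exactly when $X$ is seminormal \cite{Tra}. Gubeladze \cite{Gub} showed that it holds in all ranks when $X$ is toric. In general it fails. The purpose of this paper is to describe all the bundles that appear, in each rank, and to show that they are governed by the Du Bois complexes $\DB^p_X$.

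Shen, Venkatesh and Vo \cite{SVV} call $X$ \emph{pre-$k$-Du Bois} if $\H^q\DB^p_X=0$ for all $q>0$ and $p\le k$. Their \emph{$k$-Du Bois} varieties are in particular seminormal and pre-$k$-Du Bois. Toric varieties and quotient singularities are pre-$k$-Du Bois for every $k$, while cones exhibit many intermediate behaviours.

The link with vector bundles is understood \emph{stably}. Corti\~nas, Haesemeyer, Walker and Weibel \cite{CHWW1,CHWW2} computed $K_0(X\times\AA^1)/K_0(X)$, and $K_0$ of cones, by means of cdh-differential forms. The relation between $K$-theory and higher singularities was developed further in \cite{Shen,BPS}. However, $K_0$ says little about bundles whose rank is below the dimension. It does not decide whether a given class is represented in a given rank, nor whether a representative is unique. Earlier results on these questions, such as \cite{And,Rao}, require small dimension or large rank.

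Our main theorem has no such restriction. Let $R=\bigoplus_{i\ge0}R_i$ be a finitely generated graded $\CC$-algebra, not necessarily reduced. The two basic examples are $R=A[t]$ and the coordinate ring of a cone. The group $\tK(R)=\ker(K_0(R)\to K_0(R_0))$ is a $\QQ$-vector space, and it is the direct sum of the eigenspaces $\tK^{(j)}(R)$ of the Adams operations.

\begin{thmx}\label{A}
Let $P_0$ be a projective $R_0$-module of rank $r\ge1$ with trivial determinant. Then
\[P\longmapsto\big(c_j(P)-c_j(P_0\otimes_{R_0}R)\big)_{1\le j\le r}\]
is a bijection from the set of isomorphism classes of finitely generated projective $R$-modules $P$ with $P/R_+P\cong P_0$ onto $\bigoplus_{j=1}^r\tK^{(j)}(R)$.
\end{thmx}

Thus every conceivable sequence of Chern classes occurs, and it occurs exactly once. To express this geometrically, we isolate the part of the higher Du Bois condition that is seen in rank $r$.

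\begin{definition}
A variety $X$ satisfies \emph{condition $(D_r)$} if it is seminormal and
\[\H^q\DB^p_X=0\qquad\text{for } 1\le q\le r-1 \text{ and } 0\le p\le q.\]
\end{definition}

\begin{thmx}\label{B}
Let $X$ be an affine variety.
\begin{enumerate}
\item If $X$ satisfies $(D_r)$, then for every $m$, each vector bundle of rank at most $r$ on $X\times\AA^m$ is pulled back from $X$. This applies with $r=k+1$ when $X$ is seminormal and pre-$k$-Du Bois.
\item If $X$ is defined over $\overline\QQ$ and does not satisfy $(D_r)$, then some vector bundle of rank $r$ on $X\times\AA^1$ is not pulled back from $X$.
\end{enumerate}
\end{thmx}

For $r=1$ this is Traverso's theorem. For toric varieties it recovers Gubeladze's theorem over $\CC$, and it applies equally to quotients by arbitrary finite groups (Corollary \ref{quot}). For local complete intersections, condition $(D_r)$ follows from a codimension bound alone.

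\begin{corollaryx}\label{C}
Let $X$ be an affine local complete intersection with $\codim_X X_{\rm sing}\ge 2r$. Then every vector bundle of rank at most $r$ on $X\times\AA^m$ is pulled back from $X$.
\end{corollaryx}

For cones we obtain a complete list of vector bundles. Below, $\Omega^p_{X/\QQ}$ denotes the sheaf of absolute differential forms.

\begin{thmx}\label{D}
Let $X\subset\PP^N$ be a smooth, connected, projectively normal variety of dimension $n\ge1$, with affine cone $C(X)$. For every $r\ge1$, Chern classes give a bijection
\[\{\text{vector bundles of rank $r$ on }C(X)\}/{\cong}\ \xrightarrow{\ \sim\ }\ \bigoplus_{p=1}^{r-1}\ \bigoplus_{m\ge1}H^p(X,\Omega^p_{X/\QQ}(m)).\]
If $X$ is a complete intersection, then all bundles of rank at most $(n+1)/2$ on $C(X)$ are trivial. This bound is sharp for all $n\ge2$.
\end{thmx}

For instance, on the cone over a smooth cubic fourfold all bundles of rank $2$ are trivial, and those of rank $3$ are parametrized by $\CC^{22}$ (Example \ref{cubic}).

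Motivic obstruction theory classifies bundles only on smooth affine schemes. We therefore replace $\Spec R$ by its henselization in an affine space, which has the same bundles. The passage to smooth algebras is in the spirit of the Bhatt--Lurie description of $K$-theory as a left Kan extension \cite[Appendix A]{EHKSY}. We then prove a rigidity theorem showing that all torsion obstructions vanish. Its proof adapts the method of Suslin, Gabber and Suslin--Voevodsky \cite{SV} (see \cite{AD} for a framed version) to a base that is not local, and to two sections that are joined by an affine line along a closed subscheme. The remaining rational obstructions are the Chern classes. The structure of $BSL_r$ enters through theorems of Asok, Bachmann, Fasel and Hopkins \cite{ABH,AFH}, which we quote.

\medskip
\textbf{Outline of the paper.} Section \ref{prelim} collects the results that we use. Section \ref{rigid} contains the rigidity theorem, and Section \ref{main} the proof of Theorem \ref{A}. Theorem \ref{B} and Corollary \ref{C} are proved in Section \ref{hom}. Section \ref{cones} treats cones.

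\section{Preliminaries}\label{prelim}

Varieties are reduced, separated schemes of finite type over $\CC$. Projective modules are finitely generated.

\subsection{Chern classes and differential forms}
For a noetherian ring $A$ of finite dimension, $K_0(A)_\QQ=\bigoplus_jK_0^{(j)}(A)$ is a graded ring, where $\psi^k$ acts on $K_0^{(j)}$ by $k^j$. We let ${\rm ch}_j(P)$ be the $j$-th component of $[P]$, and define $c_j(P)\in K_0^{(j)}(A)$ from these by Newton's formulas. If $A$ is smooth over $\CC$, then $K_0^{(j)}(A)\cong\CH^j(\Spec A)_\QQ$, and the $c_j$ are the usual Chern classes.

\begin{theorem}\label{chww}
Let $X=\Spec A$ be an affine variety.
\begin{enumerate}
\item \textup{(\cite{Tra})} $\tK^{(1)}(A[t])=0$ if and only if $X$ is seminormal.
\item \textup{(\cite{CHWW1})} For $q\ge1$, we have $\tK^{(q+1)}(A[t])\cong H^q_{\rm cdh}(X,\Omega^q_{/\QQ})\otimes_\QQ t\QQ[t]$.
\item \textup{(\cite{CHWW2})} If $R$ is the homogeneous coordinate ring of a smooth, connected, projectively normal variety $Y$, then $\tK^{(1)}(R)=0$ and
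\[\tK^{(p+1)}(R)\cong\bigoplus_{m\ge1}H^p(Y,\Omega^p_{Y/\QQ}(m))\qquad\text{for }p\ge1.\]
\end{enumerate}
\end{theorem}

The cdh-cohomology of $\Omega^p_{/\QQ}$ and of $\Omega^p_{/\CC}$ is computed on a hyperresolution. In particular $H^q_{\rm cdh}(X,\Omega^p_{/\CC})=\mathbb H^q(X,\DB^p_X)$; see \cite{CHWW1,HJ}.

\subsection{Motivic homotopy theory}
We work over $\CC$. A motivic space $\Z$ is an $\AA^1$-invariant Nisnevich sheaf of spaces on smooth varieties, and $\Z(U)$ denotes its space of sections. Connectivity refers to homotopy sheaves. A motivic spectrum $E$ is an object of $SH(\CC)$. It has a spectrum of sections $E(U)$, cohomology groups $E^{a,b}(U)$, and an infinite loop space $\Omega^\infty E$.

A simply connected motivic space has a rationalization $\Z\to\Z_\QQ$, which tensors the homotopy sheaves with $\QQ$. Rationalization preserves fiber sequences of simply connected spaces \cite{AFH}.

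\begin{theorem}\label{motivic}
Let $r\ge2$, and let $\Y$ be the motivic space $BSL_r$. It is simply connected.
\begin{enumerate}
\item \textup{(\cite{Mor,AHW})} For $U$ smooth and affine, $\pi_0\Y(U)$ is the set of isomorphism classes of bundles of rank $r$ on $U$ with a trivialization of the determinant.
\item \textup{(\cite[\S5]{AFH})} The Chern classes induce an equivalence $\Y_\QQ\simeq\prod_{j=2}^rK(\QQ(j),2j)$.
\item \textup{(\cite[\S4]{ABH})} There is a tower $\Y\to\cdots\to\Y_1\to\Y_0=*$ and there are fiber sequences
\[\Y_n\longrightarrow\Y_{n-1}\longrightarrow\Omega^\infty E_n\]
of simply connected motivic spaces, where the $E_n$ are motivic spectra. The connectivity of $\Y\to\Y_n$ tends to infinity with $n$.
\end{enumerate}
\end{theorem}

Part (2) holds because $-1$ is a square in $\CC$. Part (3) is the weakly cellular refinement of the Postnikov tower. In characteristic zero, such a tower exists for every space that is weakly $S^{p,q}$-cellular with $q\ge2$ and $p-q\ge2$. The space $BSL_r$ is weakly $S^{4,2}$-cellular, since $SL_r$ is an iterated fibration of the spheres $\AA^j\setminus0\simeq S^{2j-1,j}$ with $2\le j\le r$.

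\subsection{Transfers}\label{transfers}
Let $T$ be smooth, let $C\to\AA^1_T$ be \'etale and separated, and write $t$ for the coordinate and $\pi:C\to T$ for the projection. The form $dt$ trivializes $\Omega_{C/T}$. So for each closed subset $D\subset C$ that is finite over $T$, there is a Gysin map
\[\pi_*:E_D^{a+2,b+1}(C)\longrightarrow E^{a,b}(T).\]
It is compatible with base change in $T$, with enlarging $D$, and with shrinking $C$ around $D$; see \cite{DJK}.

A function $f$ on $C$ with zero locus $D$ defines a map $C/(C\setminus D)\to\AA^1/\GG_m$, and hence a stable cohomotopy class $[f]$ of bidegree $(2,1)$ supported on $D$. When $D$ is finite over $T$, we put
\[\tau_f(x)=\pi_*([f]\cdot x)\in E^{a,b}(T)\qquad\text{for }x\in E^{a,b}(C).\]
These maps have the following standard properties.
\begin{enumerate}
\item[(T1)] $\tau_f$ is the sum of the contributions of the connected components of $D$.
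\item[(T2)] If the zero locus of $(1-\lambda)f_0+\lambda f_1$ is finite over $T\times\AA^1_\lambda$, then $\tau_{f_0}=\tau_{f_1}$.
\item[(T3)] If $u$ is a unit, then $[ug^k]=k\langle u\rangle[g]$. Here we use that $z\mapsto z^k$ has degree $k$ in $GW(\CC)=\ZZ$; see \cite{Mor}. Also $\langle-1\rangle=1$.
\item[(T4)] If $c\in\CC$ and the divisor of $t-c$ is a section $s$ of $\pi$, then $\tau_{t-c}=s^*$.
\end{enumerate}

\subsection{Henselizations}
Let $X$ be a closed subscheme of a smooth affine variety $S$. An \emph{\'etale neighborhood} of $X$ is an affine \'etale morphism $U\to S$ that is an isomorphism over $X$. The henselization $V$ of $S$ along $X$ is the cofiltered limit of these neighborhoods. It is an affine noetherian scheme, and all its closed points lie in $X$. Restriction to $X$ is a bijection on isomorphism classes of vector bundles.

We extend functors on smooth varieties to such limits by taking filtered colimits. For example, $\Z(V)=\varinjlim_U\Z(U)$. The transfers above, and their properties, extend in the same way.

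\section{Rigidity along affine lines}\label{rigid}

In this section, $V$ is the henselization of a smooth affine variety along a closed subscheme $X$. We fix an affine \'etale morphism $C\to\AA^1_V$ that is an isomorphism over $\AA^1_X$, and we regard $\AA^1_X$ as a closed subscheme of $C$. Since $V$ is henselian, the sections $t=0$ and $t=1$ of $\AA^1_X$ extend uniquely to sections $s_0,s_1:V\to C$ with $t=0$ and $t=1$. We use the same letters for their images.

\begin{theorem}\label{rigidity}
Let $E$ be a motivic spectrum whose identity map is killed by an integer $k\ge2$. Then $s_0^*=s_1^*:E^{a,b}(C)\to E^{a,b}(V)$.
\end{theorem}

A closed subset of $C$ that is finite over $V$ has all its closed points in $\AA^1_X$. It is therefore contained in every open neighborhood of $\AA^1_X$. In particular, we may \emph{shrink} $C$ to any affine open neighborhood of $\AA^1_X$ without losing $s_0$ and $s_1$. As $C$ is affine, every open neighborhood of $\AA^1_X$ contains a principal one. After a first shrinking, the divisors of $t$ and $t-1$ on $C$ are exactly $s_0$ and $s_1$.

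We begin by compactifying $C$. The contraction argument below is the classical one of Zariski and Fujita.

\begin{lemma}\label{compact}
After shrinking, $C$ is an open subscheme of a projective $V$-scheme $\overline C$ on which $s_0$ is an ample Cartier divisor. The inclusion $\AA^1_{X_{\rm red}}\to C$ extends to a morphism $\PP^1_{X_{\rm red}}\to\overline C$ that sends the section at infinity into $\overline C\setminus C$.
\end{lemma}

\begin{proof}
By Zariski's main theorem, $C$ is open in a scheme $\widetilde C$ that is finite over $\PP^1_V$. The section $s_0$ is a Cartier divisor on $\widetilde C$, and it is affine. Hence the maps
\[H^1(\widetilde C,\O((m-1)s_0))\longrightarrow H^1(\widetilde C,\O(ms_0))\]
are surjective. These are finite modules over a noetherian ring, so the maps are bijective for $m\gg0$. For such $m$, every section of $\O(ms_0)|_{s_0}$ lifts to $\widetilde C$, and so $\O(ms_0)$ is globally generated.

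Let $\rho:\widetilde C\to\overline C$ be the Stein factorization of the resulting morphism to a projective space over $V$. The points that are isolated in their $\rho$-fibers form an open set $W$. It satisfies $\rho^{-1}\rho(W)=W$, and $\rho|_W$ is an open immersion. Over a point of $X$, the line $\AA^1$ is open in the fiber of $\widetilde C$ and meets $s_0$, so it is not contracted. Thus $\AA^1_X\subset W$, and we shrink $C$ into $W$. Then $s_0$ is a Cartier divisor on $\overline C$. It is ample, because $\O(ms_0)$ is the pullback of an ample line bundle and $\rho_*\O=\O$.

For a reduced ring $A$, the ring $A[u]$ is integrally closed in $A[u,u^{-1}]$. Since $\widetilde C$ is finite over $\PP^1_V$, the section $\AA^1_{X_{\rm red}}\to\widetilde C$ therefore extends to $\PP^1_{X_{\rm red}}$. The section at infinity does not meet $C$. Composing with $\rho$ gives the last assertion.
\end{proof}

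From now on we fix such a compactification, and let $Z=\overline C\setminus C$ with its reduced structure.

\begin{lemma}\label{root}
There are a line bundle $M$ on $\overline C$, a trivialization $\theta$ of $M|_Z$, and an isomorphism $M^k\cong\O(s_1-s_0)$ that takes $\theta^k$ to the canonical trivialization along $Z$. Moreover, $M$ is trivial on an open neighborhood of $\AA^1_X$.
\end{lemma}

\begin{proof}
Let $j:C\to\overline C$ be the inclusion, and let $\Pic(\overline C,Z)$ be the group of line bundles trivialized along $Z$. The Kummer sequence for the \'etale sheaf $\ker(\GG_{m,\overline C}\to\GG_{m,Z})$ gives an injection
\[\Pic(\overline C,Z)/k\hookrightarrow H^2_{\text{\'et}}(\overline C,j_!\mu_k)=H^2_{\text{\'et}}(V,R\pi_!\mu_k).\]
By Gabber's affine base change theorem \cite{Gab}, the last group is unchanged when we restrict from $V$ to $X$. Over $X$, the morphism $\pi$ is the projection $\AA^1_X\to X$. So proper base change gives $(R\pi_!\mu_k)|_X\cong\ZZ/k[-2]$. The group is therefore $H^0(X,\ZZ/k)$, and the class of a divisor is its degree on the fibers. Since $s_1-s_0$ has degree zero, it is divisible by $k$ in $\Pic(\overline C,Z)$. This gives $M$ and $\theta$.

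The pullback of $M$ to $\PP^1_{X_{\rm red}}$ has degree zero on the fibers, so it comes from $X_{\rm red}$. It is trivial at infinity, by means of $\theta$. Hence it is trivial. Thus $M$ is trivial on $\AA^1_{X_{\rm red}}$. A generator lifts to a section of $M$ on the affine scheme $C$, and this section generates $M$ near $\AA^1_X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigidity}]
For $N\ge1$, put $L=M(Ns_0)$. Then $L^k\cong\O(s_1+(Nk-1)s_0)$. Let $\sigma$ be the canonical section of this line bundle. We regard $\theta$ as a section of $L|_Z$, so that $\theta^k=\sigma|_Z$. By Serre vanishing, for $N\gg0$ it lifts to a section $\nu\in H^0(\overline C,L)$.

The function $f_0=(t-1)t^{Nk-1}$ has the same divisor on $C$ as $\sigma$. So there is a trivialization of $L^k|_C$ that takes $\sigma$ to $f_0$. Let $f_1$ be the function that corresponds to $\nu^k$.

The section $(1-\lambda)\sigma+\lambda\nu^k$ restricts to $\theta^k$ on $Z\times\AA^1_\lambda$, so it does not vanish there. Its zero locus is thus proper over $V\times\AA^1_\lambda$ and contained in the affine scheme $C\times\AA^1_\lambda$. Hence it is finite, and (T2) gives
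\[\tau_{f_0}=\tau_{f_1}.\]

We compute both sides. By Lemma \ref{root}, $L$ is trivial on a neighborhood of $\AA^1_X$. This neighborhood contains the zero locus of $f_1$, which is finite over $V$. There we have $f_1=ug^k$ with $u$ a unit. By (T3), the class $[f_1]$ is divisible by $k$, and so $\tau_{f_1}=0$.

On the other hand, the factor $t^{Nk-1}$ equals $1$ along $s_1$, and the factor $t-1$ equals $-1$ along $s_0$. By (T1), (T3) and (T4),
\[\tau_{f_0}=s_1^*+(Nk-1)s_0^*=s_1^*-s_0^*.\qedhere\]
\end{proof}

\section{Classification by Chern classes and corollaries}\label{main}

Let $R$ be as in Theorem \ref{A}. Write $R=B/I$, where $B$ is a polynomial ring on finitely many variables of nonnegative degrees and $I$ is a homogeneous ideal. Let $V$ be the henselization of $\Spec B$ along $X=\Spec R$, and let $V_0$ be the henselization of $\Spec B_0$ along $\Spec R_0$. The maps $B_0\to B\to B_0$ induce morphisms
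\[V_0\xrightarrow{\ i\ }V\xrightarrow{\ p\ }V_0,\qquad p\circ i={\rm id}.\]
Bundles on $V$ and $V_0$ are the same, up to isomorphism, as projective modules over $R$ and $R_0$. In particular
\begin{equation}\label{chow}
\tK^{(j)}(R)\cong\ker\big(i^*:\CH^j(V)_\QQ\to\CH^j(V_0)_\QQ\big),
\end{equation}
compatibly with Chern classes. So it suffices to prove Theorem \ref{A} for $V$ and $V_0$.

We first outline the argument. Rigidity shows that $V$ and $V_0$ have the same cohomology in every theory with finite coefficients. The tower of Theorem \ref{motivic}(3) transfers this from spectra to $BSL_r$. It follows that bundles on $V$ differ from bundles on $V_0$ only by rational invariants, and Theorem \ref{motivic}(2) identifies these invariants.

\begin{proof}[Proof of Theorem \ref{A}]
\textbf{Step 1.} \emph{For every motivic spectrum $E$, the fiber $\widetilde E$ of $i^*:E(V)\to E(V_0)$ has uniquely divisible homotopy groups.}

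We must show that $\widetilde E/\ell=0$ for every prime $\ell$. The identity of $E/\ell$ is killed by $\ell^2$. So we may assume that the identity of $E$ is killed by some $k\ge2$, and show that $i^*$ is bijective on cohomology. Since $i^*p^*={\rm id}$, it is enough to prove that $p^*i^*={\rm id}$.

A class on $V$ comes from a class $x$ on an \'etale neighborhood $U\to\Spec B$ of $X$. The grading defines an action
\[h:\Spec B\times\AA^1\to\Spec B,\qquad h^*(b)=t^db\ \text{ for }b\in B_d,\]
which maps $X\times\AA^1$ into $X$. Let $C\to\AA^1_V$ be the pullback of $U$ along $h$. It is affine and \'etale, and it is an isomorphism over $\AA^1_X$.

Lifts from $V$ to $U$ are determined by their restrictions to $X$. Therefore the composition of $s_1$ with $C\to U$ is the canonical map $V\to U$. For the same reason, the composition of $s_0$ with $C\to U$ is the canonical map precomposed with $i\circ p$. Theorem \ref{rigidity} now gives $x|_V=p^*i^*(x|_V)$, as required.

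Taking for $E$ the spectra that represent $K$-theory and motivic cohomology, we see in particular that $\tK(R)$ and $\ker(\Pic V\to\Pic V_0)$ are $\QQ$-vector spaces.

\medskip
\textbf{Step 2.} Call a simply connected motivic space $\Z$ \emph{good} if the square
\[\begin{tikzcd}
\Z(V)\ar[r]\ar[d,"i^*"']&\Z_\QQ(V)\ar[d,"i^*"]\\
\Z(V_0)\ar[r]&\Z_\QQ(V_0)
\end{tikzcd}\]
is homotopy cartesian. \emph{We claim that $\Y=BSL_r$ is good for $r\ge2$.}

By Step 1, the map $\widetilde E\to\widetilde E\otimes\QQ$ is an equivalence for every $E$. So the analogous square of spectra is cartesian, and each $\Omega^\infty E_n$ is good. Rationalization preserves the fiber sequences of Theorem \ref{motivic}(3). So does evaluation on $V$ or $V_0$, because filtered colimits commute with finite limits. By induction on $n$, every $\Y_n$ is good.

All the \'etale neighborhoods involved have Nisnevich cohomological dimension at most $\dim B$. Hence the connectivity of $\Y(V)\to\Y_n(V)$ tends to infinity with $n$. The same holds at the other three corners of the square. It follows that $\Y$ is good.

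\medskip
\textbf{Step 3.} \emph{We classify the bundles with trivial determinant, for $r\ge2$.}

By Theorem \ref{motivic}(2), $\Y_\QQ$ is an infinite loop space. The section $p^*$ therefore splits the right vertical map above:
\[\Y_\QQ(V)\simeq\Y_\QQ(V_0)\times F,\qquad \pi_0F=\bigoplus_{j=2}^r\tK^{(j)}(R),\]
where we have used \eqref{chow}. Step 2 then gives $\Y(V)\simeq\Y(V_0)\times F$.

Fix a trivialization $\omega_0$ of $\det P_0$. Consider the isomorphism classes of pairs $(P,\omega)$ on $V$, with $\omega$ a trivialization of $\det P$, whose restriction to $V_0$ is isomorphic to $(P_0,\omega_0)$. By Theorem \ref{motivic}(1), they correspond bijectively to $\pi_0F$, by means of the classes $c_j(P)-p^*c_j(P_0)$.

Let $\mathcal S$ be the set of isomorphism classes of bundles $P$ on $V$ with trivial determinant and $i^*P\cong P_0$. Every such $P$ underlies a pair as above, since we can rescale $\omega$ by a unit pulled back from $V_0$. The bijection just obtained factors through the resulting surjection onto $\mathcal S$, because Chern classes do not depend on $\omega$. Hence
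\[\mathcal S\longrightarrow\bigoplus_{j=2}^r\tK^{(j)}(R)\]
is bijective.

\medskip
\textbf{Step 4.} \emph{We allow arbitrary determinants.}

By Step 1, the group $\ker(\Pic V\to\Pic V_0)$ is uniquely divisible, so $c_1$ identifies it with $\tK^{(1)}(R)$. This settles the case $r=1$.

For $r\ge2$, it shows that every $P$ with $i^*P\cong P_0$ can be written uniquely as $L\otimes P'$, with $L\in\ker(\Pic V\to\Pic V_0)$ and $P'\in\mathcal S$. We have $c_1(P)=r\,c_1(L)$ and
\[c_j(P)=c_j(P')+\sum_{a<j}\binom{r-a}{j-a}c_1(L)^{j-a}c_a(P').\]
The sum lies in $\tK^{(j)}(R)$, and it involves only $c_1(L)$ and lower Chern classes of $P'$. So for fixed $L$, the passage from $(c_j(P'))_{j\ge2}$ to $(c_j(P))_{j\ge2}$ is a triangular bijection. Together with Step 3, this completes the proof.
\end{proof}

\begin{corollary}\label{split}
Let $P$ be a projective $R$-module of rank $r$ such that $P/R_+P$ is free, and let $0\le s\le r$.
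\begin{enumerate}
\item $P$ has a free direct summand of rank $r-s$ if and only if $c_j(P)=0$ for all $j>s$.
\item If $Q$ is stably isomorphic to $P$ and $Q/R_+Q$ is free of rank $r$, then $Q\cong P$.
\end{enumerate}
\end{corollary}

\begin{proof}
The condition in (1) is clearly necessary. If it holds, choose $P'$ of rank $s$ with $P'/R_+P'$ free and with the same Chern classes as $P$. For $s\geq 1$ this is possible by Theorem \ref{A}, and for $s=0$ we take $P'=0$. Then $P\cong P'\oplus R^{r-s}$, again by Theorem \ref{A}. For (2), stably isomorphic modules have the same Chern classes.
\end{proof}

A special case of (2), after passing to a filtered colimit, is that stably free modules over $A[t]$ are free for every local $\CC$-algebra $A$. This is the case of $\CC$-algebras of the question of Suslin studied in \cite{Rao}.

\section{Higher Du Bois singularities and homotopy invariance}\label{hom}

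It remains to pass from absolute forms to Du Bois complexes. On a smooth variety $Y$, the sheaf $\Omega^q_{Y/\QQ}$ has a natural filtration with graded pieces
\begin{equation}\label{filt}
\Omega^{q-p}_{\CC/\QQ}\otimes_\CC\Omega^p_{Y/\CC},\qquad0\le p\le q.
\end{equation}
A model of $Y$ over $\overline\QQ$ splits this filtration, functorially in the model. The following lemma is of the same kind as the comparisons made in \cite{CHWW1,Shen}.

\begin{lemma}\label{compare}
Let $X=\Spec A$ be an affine variety. If $X$ satisfies $(D_r)$, then $\tK^{(j)}(A[t])=0$ for $1\le j\le r$. The converse holds if $X$ is defined over $\overline\QQ$.
\end{lemma}

\begin{proof}
The case $j=1$ is Theorem \ref{chww}(1). Let $j=q+1\ge2$, and apply \eqref{filt} on a hyperresolution of $X$. We find that $H^q_{\rm cdh}(X,\Omega^q_{/\QQ})$ has a finite filtration whose graded pieces are subquotients of
\[\Omega^{q-p}_{\CC/\QQ}\otimes_\CC H^0(X,\H^q\DB^p_X),\qquad0\le p\le q.\]
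If $X$ is defined over $\overline\QQ$, we choose the hyperresolution over $\overline\QQ$. Then the group is the direct sum of these spaces. Since $\Omega^a_{\CC/\QQ}\ne0$ for all $a\ge0$, both assertions follow from Theorem \ref{chww}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
(1) We have $\DB^p_{X\times\AA^1}\cong\DB^p_X[t]\oplus\DB^{p-1}_X[t]\,dt$, and $X\times\AA^1$ is seminormal when $X$ is. So $(D_r)$ passes to $X\times\AA^1$, and we may assume that $m=1$.

Let $X=\Spec A$, and let $P$ be a projective $A[t]$-module of rank at most $r$. By Quillen's patching theorem \cite{Qui}, it suffices to show that $P$ is extended locally on $X$. Condition $(D_r)$ is local, so we may assume that $P/tP$ is free. By Theorem \ref{A} and Lemma \ref{compare}, there is then only one such $P$ of the given rank. Hence $P$ is free.

(2) By Lemma \ref{compare}, $\tK^{(j)}(A[t])\ne0$ for some $j\le r$. Theorem \ref{A} gives a nontrivial bundle of rank $r$ on $X\times\AA^1$ that is trivial along $t=0$. Such a bundle is not pulled back from $X$.
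\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Put $c=\codim_XX_{\rm sing}\ge2r$. As $c\ge2$, the variety $X$ is normal. Musta\c t\u a and Popa \cite{MP} showed that a local complete intersection satisfies $\H^q\DB^p_X=0$ for $1\le q<c-p-1$. For $p\le q\le r-1$ we have $p+q\le2r-2<c-1$. So $(D_r)$ holds, and Theorem \ref{B} applies.
\end{proof}

\begin{corollary}\label{quot}
Let $X$ be a normal affine toric variety, or the quotient of a smooth affine variety by a finite group. Then every vector bundle on $X\times\AA^m$ is pulled back from $X$. If $G\subset GL_n(\CC)$ is finite, then every vector bundle on $\AA^n/G$ is trivial.
\end{corollary}

\begin{proof}
These varieties are normal and pre-$k$-Du Bois for all $k$; see \cite{SVV}. So Theorem \ref{B} gives the first assertion. For the second, pull the bundle back along the scaling action $(\AA^n/G)\times\AA^1\to\AA^n/G$, and compare the restrictions to $t=0$ and $t=1$.
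\end{proof}

\section{Cones over smooth projective varieties}\label{cones}

We recall two classical facts. If $X$ is a smooth complete intersection of dimension $n$ and $m\ge1$, then
\begin{equation}\label{bott}
H^q(X,\Omega^p_X(m))=0\qquad\text{for }q>0\text{ and }p+q\ne n.
\end{equation}
If moreover $X\subset\PP^{n+1}$ is a hypersurface of degree $d$ with Jacobian ring $J$, then
\begin{equation}\label{jac}
H^q(X,\Omega^{n-q}_X(m))\cong J_{(q+1)d-n-2+m}\qquad\text{for }0<q<n.
\end{equation}
The ring $J$ is nonzero exactly in the degrees $0,\dots,(n+2)(d-2)$.

\begin{proof}[Proof of Theorem \ref{D}]
The bijection follows from Theorem \ref{A}, with $R_0=\CC$, and Theorem \ref{chww}(3).

Let $X$ be a complete intersection, and let $2r\le n+1$. For $1\le p\le r-1$ and $0\le a\le p$, we have $a+p<n$. So $H^p(X,\Omega^a_X(m))=0$ by \eqref{bott}, and then $H^p(X,\Omega^p_{X/\QQ}(m))=0$ by \eqref{filt}. Thus all bundles of rank $r$ on $C(X)$ are trivial.

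For sharpness, let $n\ge2$, and let $X$ be any smooth hypersurface of degree $d\ge3$ defined over $\overline\QQ$. Put $q=\lceil n/2\rceil$, so that $0<q<n$ and $n-q\le q$. We have
\[n+1-q=\lfloor n/2\rfloor+1>(n+2)/d.\]
Equivalently, $(q+1)d-n-2<(n+2)(d-2)$. So the group \eqref{jac} is nonzero for some $m\ge1$. As the filtration \eqref{filt} splits, $H^q(X,\Omega^q_{X/\QQ}(m))\ne0$. Hence $C(X)$ carries a nontrivial bundle of rank $q+1=\lfloor(n+1)/2\rfloor+1$.
\end{proof}

\begin{example}\label{cubic}
Let $X$ be any smooth cubic fourfold. Its Jacobian ring has Hilbert function $(1,6,15,20,15,6,1)$. For $m\ge1$, the sheaves $\O_X(m)$ and $\Omega^1_X(m)$ have no higher cohomology, so the cone is pre-$1$-Du Bois. By \eqref{filt}, \eqref{bott} and \eqref{jac}, the only nonzero groups in Theorem \ref{D} are
\[H^2(X,\Omega^2_{X/\QQ}(m))\cong J_{3+m},\qquad m=1,2,3.\]
Thus every bundle of rank at most $2$ on the five-dimensional cone is trivial. The bundles of rank $3$ are classified by $J_4\oplus J_5\oplus J_6\cong\CC^{22}$. Every bundle of larger rank is the direct sum of a trivial bundle and a unique bundle of rank $3$. In particular, the bound $k+1$ in Theorem \ref{B} cannot be raised for $k=1$.
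\end{example}

\begin{example}
Let $X$ be a smooth quartic surface, embedded by $\O_X(l)$. The same computation shows that, in each rank $r\ge2$, the bundles on the cone are classified by $\bigoplus_{m\ge1}J_{4+lm}$. For $l=1,2,3,4$ this space has dimension $31,11,4,1$ respectively, and it vanishes for $l\ge5$. So all vector bundles on the cone are trivial exactly when $l\ge5$. By \cite{SVV}, this is also exactly when the cone has $1$-Du Bois singularities.
\end{example}

\end{document}
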